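\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Reidemeister moves for arboreal skeleta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Reidemeister theorem for skeleta of Weinstein domains. For each $n\geq 2$ there is a finite list of local moves on positive arboreal spaces of dimension $n$, such that two compact spaces are related by these moves if and only if their Weinstein thickenings are deformation equivalent as stably polarized domains. Thus stably polarized Weinstein domains are classified by positive arboreal spaces modulo finitely many local relations.
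\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

A surface with boundary can be encoded by a ribbon graph, and two graphs encode the same surface exactly when they differ by a few local moves. The arborealization program, begun by Nadler~\cite{Narb, Nexp}, asks for the same two statements for Weinstein domains of every dimension. The first was obtained for polarized domains by \'Alvarez-Gavela, Eliashberg and Nadler~\cite{AGENpos}. This paper proves the second.

We begin with the statement and an outline of its proof, and then compare it with earlier work.

\subsection{Main results}

Fix $n\geq 2$. By an \emph{arboreal space} we mean the germ of a symplectic $2n$-manifold along a closed subset $K$ that is locally symplectomorphic to one of the \emph{positive} arboreal models. These models are indexed by rooted trees. As in~\cite{Nexp}, we allow marked leaves, which give $K$ a free boundary. (See Sect.~\ref{s arb} for the definitions.)

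A compact arboreal space $K$ is the skeleton of a Weinstein domain $W(K)$, well defined up to deformation, which carries a canonical Lagrangian plane field. A \emph{stable polarization} of a Weinstein domain $W$ is a Lagrangian subbundle of $TW\oplus\C^N$, taken up to enlarging $N$. Two stably polarized domains are \emph{equivalent} if they are related by a diffeomorphism, a Weinstein homotopy and a homotopy of stable polarizations.

A \emph{move} consists of arboreal spaces $A,A'$, compact subsets $E\subset A$, $E'\subset A'$, and an isomorphism $A\setminus E\simeq A'\setminus E'$. To apply it to $K$, identify a neighborhood of $E$ with an open subset of $K$ and replace $E$ by $E'$. Moves may be used in either direction.

\begin{thm}\label{thm main}
For every $n\geq2$ there is a finite list $\cM_n$ of moves such that $K\mapsto W(K)$ induces a bijection
$$
\frac{\{\text{compact arboreal $n$-spaces}\}}{\text{isomorphisms and }\cM_n}
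\ \xrightarrow{\ \sim\ }\
\frac{\{\text{stably polarized Weinstein $2n$-domains}\}}{\text{equivalence}}.
$$
\end{thm}

The new assertion is injectivity. It applies to arboreal skeleta however they were obtained.

\begin{corollary}\label{cor main}
Let $W_0,W_1$ be Weinstein domains of dimension $2n$ with positive arboreal skeleta. Then $W_0$ and $W_1$, with their canonical stable polarizations, are equivalent if and only if their skeleta are related by isomorphisms and moves from $\cM_n$.
\end{corollary}

\begin{remark}
The list depends only on $n$. Its members are described by type in the appendix. Some of them are produced by applying an $h$-principle once to a fixed local model, so we do not obtain a picture of each move, and we make no attempt at a minimal list.
\end{remark}

\begin{remark}
The skeleta constructed in~\cite{AGENpos} have smooth boundary and belong to our class. The intermediate spaces may have marked leaves, and one should expect this. Attaching an annulus to $T^2$ along an essential circle does not change the thickening, but it changes the mod $2$ homology class of the boundary. Among spaces with smooth boundary, no move with contractible support can do that.
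\end{remark}

\subsection{Sketch of arguments}

Consider first the cone over a Legendrian $\Lambda$ in the boundary of a ball, and view the ball as a cotangent bundle of the disc $D^n$. If the front of $\Lambda$ is immersed and generic, the cone can be traded for the arboreal space $D^n\cup\Cone(\Lambda)$. Cusp edges do no harm, since prolonging one sheet beyond a cusp edge turns it into a trivalent edge. An $h$-principle of \'Alvarez-Gavela removes all other caustics, also in families. A generic path of the resulting fronts has only finitely many kinds of accidents, and these give moves.

For a general domain we do the same in each handle, working from the top down. At each stage the skeleton is arboreal above some level, and it meets that level in an arboreal Legendrian. Two points then need an argument.

First, a choice made in one handle alters the Legendrian that is passed down, so it could alter everything below. We show that it does so by a sequence of standard changes, each inside a Darboux ball. Such a ball can be moved off every handle of positive index. Its whole effect is then one move at a minimum.

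Second, the procedure applied to $W(K)$ does not return $K$. We compare the two one handle at a time. After cancelling handles are created around a critical point, the difference is confined to a subdomain of bounded complexity, and this is again one move.

\subsection{Motivations}

Nadler~\cite{Nexp} deformed Legendrian singularities to arboreal ones without changing their microlocal sheaves, and proposed arboreal skeleta as the higher-dimensional ribbon graphs. Starkston~\cite{St} arborealized Weinstein $4$-manifolds. \'Alvarez-Gavela, Eliashberg and Nadler proved that the local models are rigid~\cite{AGENmod}, and that a domain can be deformed to have a positive arboreal skeleton exactly when it admits a polarization~\cite{AGENpos}. This covers cotangent bundles and affine complete intersections. Some tangential hypothesis is needed for any arboreal skeleton to exist~\cite{ALW}.

The closest earlier result on uniqueness is in~\cite[\S1.2]{AGENpos}: skeleta of equivalent domains cobound a positive arboreal concordance of one higher dimension. A concordance need not be a sequence of local changes, nor need its slices have the same thickening. The Reidemeister theorem is set as the next goal in~\cite{AGENmod} and~\cite[\S1.3]{AGENpos}, and is described as work in progress in~\cite{AGsurvey}. We know of no earlier proof. Local mutations of arboreal spaces were studied by Zorn~\cite{Z}. Complete sets of moves are known for handle decompositions~\cite{CE} and for Lefschetz fibrations~\cite{BHH}, but there the data are taken up to arbitrary contact or symplectic isotopy.

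Several ideas below are borrowed. Spreading a cone point over a disc and arborealizing cusps come from~\cite{Nexp,St}. Working downwards through cotangent blocks, and the role of positivity, come from~\cite{AGENpos,AGENbuild}. Our ridges are arborealized forms of the simplest ridges of~\cite{AGENridge}. Prop.~\ref{prop thick} is a version with marked leaves of~\cite[Thm.~1.9]{AGENpos}, and Lemma~\ref{lem generator} is close to a computation in~\cite{AGD}. Apart from textbook material, the results we use as inputs are the stability theorem of~\cite{AGENmod} and the two $h$-principles in Thm.~\ref{thm AG}.

\subsection{Summary of sections}

Sect.~\ref{s prelim} recalls Weinstein homotopies and the $h$-principles. Sect.~\ref{s arb} treats arboreal spaces and their thickenings. Sect.~\ref{s good} removes caustics from arboreal Legendrians and from paths of them. Sect.~\ref{s res} gives the algorithm that turns a handle presentation into an arboreal space. Sect.~\ref{s inv} shows that its output is well defined modulo finitely many moves, and proves Thm.~\ref{thm main}. An appendix lists the moves and the constants.

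%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}\label{s prelim}

Throughout, $d=n-1$ is the dimension of our Legendrians.

\subsection{Weinstein domains}

A Weinstein domain is a Liouville domain $(W,\lambda)$ whose Liouville field $Z$ is gradient-like for a Morse function. Paths may have birth--death points~\cite{CE}. A Lyapunov function exists as soon as the chain recurrent set consists of finitely many such zeros, so we often check only the dynamics. Our signs are such that $\lambda-dG$ has Liouville field $Z+X_G$.

\begin{lemma}\label{lem germ}
Let $Z_t$ be a path of gradient-like Liouville fields on a symplectic manifold $X$. Let $K_t$ be compact invariant sets, with closed union in $X\times[0,1]$, that contain the zeros of $Z_t$ and their local stable manifolds. Then the $K_t$ are the skeleta of a Weinstein homotopy of neighborhoods.
\end{lemma}

\begin{proof}
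An orbit that stays in a compact neighborhood of $K_t$ for all positive time converges to a zero, so lies in $K_t$. Hence $K_t$ is a repeller, and has small neighborhoods along whose boundary $Z_t$ points outwards~\cite{Co}. Such a neighborhood also serves for all nearby parameters.
\end{proof}

On $T^*\R^n$ let $\lambda=p\,dx-dG$ with $G=p\cdot u(x,|p|)$. Then
\begin{equation}\label{eq growth}
Z(|p|^2/2)=|p|^2-\langle p,(D_xu)p\rangle .
\end{equation}
If the symmetric part of $D_xu$ is less than $1$, then $|p|$ increases off the zero section. So the zeros, stable manifolds and recurrence of $Z$ are those of $u(\cdot,0)$.

Fix a cutoff $\chi$ equal to $1$ on $[0,1/2]$ and supported in $[0,1)$. By Cerf theory, two gradient-like fields on a compact region that agree near its boundary are joined by a gradient-like path $v_t$ fixed there. For small $\eps>0$ the forms
\begin{equation}\label{eq lift}
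p\,dx-\eps\, d\big(\chi(|p|)\,p\cdot v_t\big)
\end{equation}
then give a compactly supported Weinstein homotopy.

\subsection{Handle presentations}\label{ss handles}

Write $x=(x',x'')\in\R^k\times\R^{n-k}$. For a small constant $\delta>0$, fixed in Sect.~\ref{s res}, set
$$
v_0=(-\delta x',\tfrac12x''),\qquad G_0=p\cdot v_0,\qquad \lambda_0=p\,dx-dG_0 .
$$
The form $\lambda_0$ is invariant under $U_{n-k}$, and rescaling $x$ and $p$ multiplies it by a constant.

A \emph{presentation} of a Weinstein domain $V$ is an ordering of the zeros by a Lyapunov function, together with a chart at each zero in which $\lambda$ is a constant multiple of $\lambda_0$. It gives sublevel sets $\emptyset=V_0\subset V_1\subset\dots\subset V$.

We use the usual handle calculus, which follows from Cerf theory and the normal forms at hyperbolic and embryonic zeros~\cite[Ch.~12]{CE}. Every domain is homotopic to a presented one. A Weinstein homotopy between presented domains can be replaced by a sequence of the following:
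\begin{enumerate}
\item paths of presentations, which include handle slides, and reflections of a chart in one of the coordinates $x'$;
\item exchanges of two consecutive zeros not joined by an orbit;
\item births and deaths of a fixed cancelling pair of handles, one model for each index, attached inside a Darboux ball in some $\partial V_j$.
\end{enumerate}

\subsection{Flexibility of fronts}

A \emph{double fold} of a Legendrian $L$ with respect to a Legendrian foliation is a pair of cusp edges with opposite Maslov coorientations. Each edge is a sphere bounding a disc in $L$, and together they bound an annulus. Double folds are \emph{nested} if any two annuli are disjoint or one lies in a disc inside the other. In a family, a double fold may be born or die along a sphere $S$, where the front undergoes the product of $S$ with the first Reidemeister move.

\begin{thm}[\'Alvarez-Gavela]\label{thm AG}
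Let $L_s$, $s\in[0,1]$, be a family of Legendrian submanifolds. Let $\Gamma_{s,t}$ be a compactly supported homotopy of Lagrangian plane fields along $L_s$, with $\Gamma_{s,0}=TL_s$.

(1) Given a polyhedron of positive codimension in $L$, there are contact isotopies $\phi_{s,t}$ such that the tangent planes of $\phi_{s,t}(L_s)$ approximate $\Gamma_{s,t}$ near the polyhedron.

(2) If $\Gamma_{s,1}$ is transverse to a Legendrian foliation, there are contact isotopies $\phi_{s,t}$ such that the only tangencies of the family $\phi_{s,1}(L_s)$ with the foliation are nested double folds.

In both cases the isotopies can be taken $C^0$-small and supported near $L_s$. They can be taken trivial near a closed subset of $L$, or near an end of the parameter interval, if $\Gamma_{s,t}$ is constant in $t$ there.
\end{thm}

Part (1) is~\cite[Thm.~1.17]{AGhol} with the accompanying remarks. Part (2) is~\cite[Thm.~1.11]{AGfold} in the parametric form given in~\cite[\S6]{AGfold}.

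%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Arboreal spaces}\label{s arb}

\subsection{Local models}

Set $h(x_1)=x_1$ and $h(x_1,\dots,x_j)=x_1-h(x_2,\dots,x_j)^2$. Let $T$ be a rooted tree, and let $\R^m$ have one coordinate $x_\alpha$ for each non-root vertex. If $\alpha_1<\dots<\alpha_j=\alpha$ is the path from the root to $\alpha$, with the root omitted, put
$$
H_\alpha=\{h(x_{\alpha_1},\dots,x_{\alpha_j})=0,\quad h(x_{\alpha_i},\dots,x_{\alpha_j})\leq0\text{ for }2\leq i\leq j\},
$$
cooriented by $dx_{\alpha_1}$. The positive model $L_T\subset T^*\R^m$ of~\cite{AGENmod} is the union of its \emph{pieces}: the zero section, called the \emph{root}, and the positive conormals of the $H_\alpha$.

If some leaves of $T$ are marked, we follow~\cite{Nexp}. Add a new vertex above each marked leaf, form the model of the enlarged tree, and omit the pieces of the marked leaves. A single marked vertex gives a half-line, which we regard as its own root.

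\begin{defn}
A closed subset of a symplectic $2n$-manifold is \emph{arboreal} if each of its germs is symplectomorphic to the germ at $0$ of some $L_T\times\R^{n-m}$. An \emph{arboreal Legendrian} is locally the Legendrian lift of such a germ.
\end{defn}

Arboreal sets are stratified by the type $T$. They are locally semialgebraic and locally trivial along strata, so the stratification is Whitney. Give $x_\alpha$ weight $2^{-j}$ and $p_\alpha$ weight $1-2^{-j}$, where $j$ is the depth of $\alpha$. This defines a linear expanding Liouville field $Z_T$ preserving $L_T$. At the origin, every non-root piece is tangent to the conormal of a hyperplane $\{x_{\alpha_1}=0\}$.

\subsection{Positivity and fronts}

The Lagrangian planes transverse to a Lagrangian plane $F$ form an affine space over the quadratic forms. We fix the sign so that, for $F$ vertical in a cosphere bundle, bending a front towards its coorientation adds a nonnegative form.

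Call $F$ \emph{positive} at a point of an arboreal set or Legendrian if it is transverse to all pieces there and $T(\text{piece})-T(\text{root})\geq0$ for each piece. An arboreal Legendrian $\Lambda\subset S^*N$ is \emph{good} where the vertical distribution is positive. Its front is then \emph{generic} if the strata through distinct points of a fiber have multi-transverse projections.

\begin{prop}\label{prop cone}
(1) If $\Lambda\subset S^*N$ is good with generic front, then $N\cup\Cone(\Lambda)\subset T^*N$ is arboreal. In particular the front is locally diffeomorphic to a model front. Families of such fronts are locally trivial.

(2) The positive planes at a point form a nonempty convex subset of the planes transverse to the root, and positivity is an open condition. Thus there is a contractible space of positive plane fields $P$.

(3) On $N\cup\Cone(\Lambda)$ the field $P$ is canonically homotopic to the vertical one.
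\end{prop}

\begin{proof}
(1) The stability theorem~\cite[Thm.~1.2]{AGENmod} says the following. If arboreal Legendrian germs without marked leaves have immersed pieces and multi-transverse fronts, then the germ of $N\cup\Cone(\Lambda)$ is determined up to symplectomorphism by its signed rooted tree. A sign records the side of a front on which the next front lies, and goodness says that all signs are positive.

If there are marked leaves, restore the omitted pieces, apply the theorem, and omit them again. A restored piece has the same tangent plane at the center as the piece above it, so goodness persists. In the case of a half-space, choose the restored root so that the vertical plane is positive. For a family, apply the result to its trace in $N\times[0,1]$.

(2), (3) The planes transverse to the root are $\{\dot x=b\,\dot p\}$ with $b$ symmetric. Positivity says that $b(\nu,\nu)$ has a prescribed sign for each covector $\nu=dx_{\alpha_1}$, which is a convex condition. Take $b$ small and definite of that sign. The tangent plane of a conormal piece at $p$ is the sum of the radial line and the graph of $|p|$ times the second fundamental form. So for small $b$ the differences between conormal pieces have the same signs as they have for $\Lambda$. This gives a positive field on $N\cup\Cone(\Lambda)$, and letting $b\to0$ proves (3).

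Every model other than a half-space is such a cone, so has a positive field. Any positive plane at the center is joined to this field through positive planes. Along such a path the nearby planes remain transverse to all pieces, so the rank one differences keep their signs. This proves openness.
\end{proof}

We call a vector field \emph{tangent} to an arboreal set $K$ if it is tangent to all strata.

\begin{lemma}\label{lem patch}
(1) Local Liouville fields $Z_i$ tangent to $K$ can be patched, using any partition of unity $\chi_i$, to a Liouville field that equals $\sum\chi_iZ_i$ on $K$.

(2) A locally trivial family of arboreal spaces that is constant outside a compact set is trivial. The same holds for Legendrians.

(3) If a Liouville field $Z$ is tangent to $K$, then $K$ meets any hypersurface transverse to $Z$ in an arboreal Legendrian.
\end{lemma}

\begin{proof}
Let $\fJ$ be the sheaf of functions $G$ that vanish on $K$ and have $X_G$ tangent to $K$. It is a module over smooth functions, because $X_{fG}=fX_G$ on $K$. Two tangent Liouville fields differ by $X_G$ for a unique $G\in\fJ$, and so do two fields that locally trivialize a family. This gives (1) and (2). For Legendrians use contact Hamiltonians.

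For (3), write $K=\R_s\times K'$ near a point where $Z=\partial_s$. The assertion is clear for the field $Z'=\partial_s+p_s\partial_{p_s}+Z_{K'}$, where $Z_{K'}$ is linear. Write $Z=Z'+X_G$ and $Z_t=Z'+tX_G$. Moser's method conjugates $Z'$ to $Z$ by solving $Z_tf_t-f_t=\pm G$ with $f_t=0$ on $\{s=0\}$. The solution is an integral of $G$ along orbits, so it lies in $\fJ$, and the conjugation preserves $K$.
\end{proof}

In particular, rescaling the symplectic form or stretching a cylindrical neck does not change the isomorphism class of a compact arboreal space.

\subsection{Thickenings}

A gradient-like Liouville field near $K$ is \emph{admissible} if it is tangent to $K$ and, at each zero, its linearization is expanding normal to the stratum. Its local stable manifolds then lie in strata. For compact $K$, Lemma~\ref{lem germ} gives a Weinstein domain $W(K)$, which we polarize by $P$.

\begin{prop}\label{prop thick}
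(1) An admissible field with a Lyapunov function, given near a closed subset of $K$, extends over $K$. The same holds for paths. So $W(K)$ exists and is well defined up to equivalence.

(2) Every Weinstein domain with skeleton $K$, polarized by $P$, is equivalent to $W(K)$.
\end{prop}

\begin{proof}
(1) Work through the strata in order of dimension. On a stratum $S$, extend the given data to a gradient-like pair $(v,f)$, or to a path of pairs, with $v$ slow near its new zeros. In a product chart, the Liouville lift of $v$ plus $Z_T$ is an admissible extension of $v$.

Convex combinations of admissible extensions of $v$ are admissible. Indeed, at a zero choose a chain of incident local strata of consecutive dimensions, beginning with $S$. Their limiting tangent spaces form a flag from $TS$ to a Lagrangian plane. With its symplectic orthogonal, this gives a complete flag in $(TS)^\omega/TS$ preserved by every linearization, so the eigenvalues there combine linearly. On $TX/(TS)^\omega$ the linearization is $1-(Dv)^*$. Hence Lemma~\ref{lem patch}(1) gives an admissible extension near $S$.

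Away from the zeros, any extension of $f$ is a Lyapunov function near $S$. At a zero, add to $f$ a large multiple of a Lyapunov quadratic form in the normal coordinates. These choices are again convex.

(2) Let $x$ be a zero. On a half-space it is already admissible. Otherwise, in a model chart, $\lambda=p\,dx-dG$ with $G=p\cdot v+O(|p|^2)$ and $v$ tangent to the front. The tangent cone of $K$ contains no line outside the root. So the stable manifold is tangent to the root, and the symmetric part of $Dv$ is less than $1$ for a suitable inner product.

Slow $v$ down near $x$ by a logarithmic cutoff. Then, inside a tiny ball, join it by a slow gradient-like path to a field $v'$ that is tangent to the front and has admissible zeros. Such a $v'$ exists by (1). Lift this path with a cutoff close to the zero section. By~\eqref{eq growth}, whose error term is now $O(|p|^3)$, we get a Weinstein homotopy, since an orbit leaving a fixed neighborhood of $x$ does not return to a much smaller one. At the end $K$ is invariant and contains all stable manifolds, so it is the skeleton. Repeat at each of the original zeros.
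\end{proof}

\subsection{Configurations and sound moves}

From now on an arboreal space may have a \emph{negative end}: a boundary near which it is the cylinder $[0,1)\times\Lambda$ in the symplectization of a contact germ along an arboreal Legendrian. Admissible fields are standard there.

\begin{defn}
A \emph{configuration} $\cC=(K,\iota,V)$ consists of a compact arboreal space $K$ with negative end $\Lambda$, a stably polarized Weinstein domain $V$, a contact embedding $\iota$ of the germ along $\Lambda$ into $\partial V$, and a stable homotopy $\sigma$ along $\Lambda$ from the polarization of $V$ to $P$.
\end{defn}

We identify $\Lambda$ with its image. Join $K$ to $V$ by a cylinder, and choose an admissible field on $K$. By Lemma~\ref{lem germ}, the union of $K$, the backward orbits of $\Lambda$, and the skeleton of $V$ is the skeleton of a stably polarized domain $W(\cC)$. It is unchanged by \emph{deformations} of $\cC$, meaning families in which $K$ is locally trivial. Note that $W(\emptyset,\emptyset,V)=V$ and $W(K,\emptyset,\emptyset)=W(K)$.

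A move is \emph{sound} if each of its applications, to any configuration, preserves $W(\cC)$.

A \emph{boundary move} is a move whose spaces $A,A'$ have negative ends properly embedded in a Darboux ball $\fD\subset\R^{2d+1}$, with stable homotopies from the standard polarization. These data must agree outside $E,E'$, and $E,E'$ must meet the ends inside a smaller ball $\fD_0$. To apply it, one also embeds $\fD$ in $\partial V$, compatibly with polarizations, so that it meets $\Lambda$ exactly in the end of $A$. It is \emph{sound} if $W(\cC)$ is preserved even when only $\fD_0$ is embedded in this way.

To prove soundness it suffices to give a compactly supported path of Liouville fields and invariant sets in the model, as in Lemma~\ref{lem germ}, such that orbits of these sets enter the modified region only through the negative end. Indeed, Prop.~\ref{prop thick}(1) extends the field of the model over any ambient space, and no cycle of orbits can pass through the region.

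\begin{lemma}\label{lem ball}
Let $B'\Subset B\subset\R^n$ be concentric balls. Let $A_0,A_1$ have negative ends $\Lambda_0,\Lambda_1\subset S^*B$ that are good, with generic fronts transverse to the spheres in $B\setminus B'$. Suppose that, with the stable homotopies given by goodness, they are related by isotopies, sound moves and sound boundary moves, all supported over $\interior B'$. Then replacing $B\cup\Cone(\Lambda_0)\cup A_0$ by $B\cup\Cone(\Lambda_1)\cup A_1$ is a sound move.
\end{lemma}

\begin{proof}
Choose admissible fields $v_0',v_1'$ on $B$, tangent to the two fronts, that agree and point outwards on $B\setminus B'$. Lift them by~\eqref{eq lift}. Let $g$ vanish on $B'$ and increase radially to $1$ on $\partial B$. Then $V_B=\{|p|^2+g\leq1\}$ is a Weinstein domain for both forms, and the two are homotopic relative to the boundary, which contains $S^*B'$. In any ambient space we may cut along $\partial V_B$ and count $V_B$ as part of $V$. The two configurations then differ by the given isotopies and sound moves.
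\end{proof}

\subsection{Morse accidents}

The next lemma is the source of finiteness for generic families. See~\cite{GM} for stratified Morse functions and their density.

\begin{lemma}\label{lem Morse}
Stratify $\R^N$ by a model front $H$. Let $f$ be the germ of a submersion with a stratified Morse critical point at $0$, and $f(0)=0$. For $0<\gamma\ll r\ll1$, all faces of the box $\{|x|\leq r,\ |f|\leq\gamma\}$ are transverse to the strata, and $f$ trivializes $H$ near the side $\{|x|=r\}$. Up to locally trivial deformation, only finitely many such boxes occur.
\end{lemma}

\begin{proof}
The Morse condition defines a semialgebraic set of $2$-jets, which has finitely many components. So it suffices to choose $r$ uniformly along a path $f_s$ of germs.

Suppose $x_i\to0$ lie in a stratum $S$ not containing $0$, with $f_{s_i}(x_i)=0$. Pass to a subsequence on which $s_i\to s$, the secant lines tend to $l$, and $T_{x_i}S\to\Theta$. Whitney's condition gives $l\subset\Theta$, and clearly $df_s(l)=0$. The Morse condition gives $df_s|_\Theta\neq0$. So the tangent spaces of $S\cap f_{s_i}^{-1}(0)$ tend to a space containing $l$, and are eventually transverse to the spheres. On the stratum through $0$, the same follows from the Morse lemma. Thus all small spheres are transverse to the strata of $f_s^{-1}(0)$, and we then choose $\gamma$ by compactness.
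\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Good position}\label{s good}

\subsection{Ridges}

Start with the radial Liouville form $\theta_0$ on $T^*\R$. Create a saddle and a source, make the source radial, and adjust the holonomy around the origin. This gives a compactly supported Weinstein homotopy $\theta_t=\theta_0-dG_t$. We arrange that, for $\theta_1$, the stable manifolds and the backward orbits of the two ends of $\R$ form an arboreal tree $\tau$ with one trivalent vertex. Its root there consists of the left branch and the new leaf.

A front cusp gives a tree of the same kind: prolong the lower branch a little beyond the cusp, and let the upper branch leave it quadratically. The resulting Legendrian tree is good. We put the leaf of $\tau$ on the side for which the two trees have the same planar type. After the cusp curve is identified with the zero section, they are then related by a compactly supported contact isotopy.

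A \emph{ridge datum} on $K$ is a compactly supported function $\mu$ on its smooth locus for which the half-integers are regular values, also on the negative end. Let $K^\mu$ be obtained by replacing $\Sigma\times\R$ by a thin copy of $\Sigma\times\tau$ along $\Sigma=\mu^{-1}(\frac12+\Z)$. Its end $\Lambda^\mu$ is obtained in the same way from the Legendrian lift of $\tau$.

Across a ridge the positive field makes a half turn, as the tangent plane does across a cusp. We orient the copies of $\tau$ so that
$$
P^\mu=\exp(i\pi f\,u\otimes u)\,P .
$$
Here $u$ is the unit normal of $\Sigma$ in the direction of increasing $\mu$, and $f$ is the integer nearest to $\mu$, smoothed across $\Sigma$. Add a trivial line with unit vector $e$, rotate $u$ to $e$, and then scale $f$ to zero. This is a canonical stable homotopy from $P^\mu$ to $P$, so we obtain a configuration $\cC^\mu$.

\begin{lemma}\label{lem ridge}
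Any change of ridge datum is a composition of deformations, moves and boundary moves from a finite list. These \emph{ridge moves} are sound.
\end{lemma}

\begin{proof}
Along a generic path of functions, $\Sigma$ changes by Morse surgeries in the interior or on the end. The Morse lemma gives finitely many models $\Sigma_\pm$, in $\R^n$ or in a half-space.

Choose gradient-like fields $v_\pm$ on the model that point inwards along the end and have the form $v_{\Sigma_\pm}+\frac12x\partial_x$ on a collar of $\Sigma_\pm$. Arrange that they agree on a shell $\{1\leq g\leq2\}$ surrounding the surgery, and that $g$ increases along them there. Lift them to the cotangent bundle. Over the collar the Liouville form is $\lambda_\Sigma+\theta_0$.

Let $\rho$ be a nondecreasing function of $g|_\Sigma$, constant for $g\leq1$ and equal to $1$ near $g=2$. Consider the form $\lambda_\Sigma+\theta_0-d(G_\rho)$. Where $\rho$ is constant this is a product, and elsewhere $g$ increases, so it is gradient-like. As invariant set take the stable manifolds together with the backward orbits of the part of $K^\mu$ near $g=2$. For $\rho\equiv1$ this is $K^\mu$.

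Now lower $\rho$ to $0$ on $\{g\leq1\}$, pass from $v_-$ to $v_+$ there, and raise $\rho$ again. Throughout, the end is the $1$-jet space of the end of the model, and shrinking the fibers keeps the changes inside $\fD_0$. This proves soundness. The polarizations agree because the homotopy $P^\mu\simeq P$ is canonical.
\end{proof}

We use two basic ridge data near the end. A \emph{hemisphere} equals $\pm1$ on a small half-ball. An \emph{arch} equals $\pm1$ on a thin half-tube around a hypersurface of $\Lambda$. A ridge datum is \emph{simple} if, up to isotopy, it results from successively inserting hemispheres and arches along small spheres, each in the smooth locus of the previous space.

\subsection{Formal and genuine solutions}

Fix a configuration, and an open set $U\subset\partial V$ identified with an open subset of $S^*\R^n$. Fix a homotopy over $U$ between the polarization of $V$ and the vertical distribution $F$. Then $\sigma$ becomes a stable homotopy from $F$ to $P$. Also fix a compact set $Q\subset U$ and an open set $O\subset\partial V$.

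\begin{defn}
A \emph{position} is a simple ridge datum $\mu$ with a contact isotopy that takes $\Lambda^\mu$ into $O$. A \emph{formal solution} is a position together with the following data along the resulting Legendrian near $Q$: a homotopy from $F$ to $P$ inside the contact distribution, and a homotopy between its stabilization and $\sigma$. It is \emph{genuine} if the first homotopy runs through positive planes.
\end{defn}

A genuine solution is good near $Q$. Let $\Phi$ be the homotopy fiber of $U_d/O_d\to U/O$. Then $\sigma$ is a section of a bundle with fiber $\Phi$, and the data of a formal solution are a null-homotopy of this section.

Consider the three model Legendrians in $J^1\R^d$ whose central stratum has codimension at most one: smooth, half-space and trivalent. A \emph{local change} is a formal solution on one of them that is standard outside a compact set. One applies it by making a solution genuine near a point and inserting a small dilated copy there. A \emph{kink} is a pair of genuine solutions on one of these models, with generic fronts, that agree outside a compact set. It is applied at small scale in front coordinates.

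\subsection{Creases}

Take either of the two fronts created by the first Reidemeister move, and replace both cusps by trees. Call the product of the result with a hypersurface $S$ a \emph{crease} along $S$. Inserting a thin crease into a good smooth Legendrian keeps it good. Up to isotopy, it is the insertion of an arch along $S$.

Suppose $S$ bounds a domain. Then inserting a crease takes genuine solutions to genuine solutions. To see this, compare the homotopy $P^\mu\simeq P$ given by goodness with the canonical one. Both are constant in the directions of $S$. So their difference is a map to $\Omega(U/O)$ that factors through the collapse of the collar of $S$ to $\R/\Z$. This collapse lifts to $\R$, with value $1$ inside the domain and $0$ outside, and so has a canonical null-homotopy.

The birth of a small sphere and the Morse surgeries of $S$ therefore give finitely many \emph{crease kinks}.

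Call two formal solutions \emph{crease equivalent} if they become homotopic after creases along small spheres are inserted in both. This relation is transitive, because two sequences of insertions can be made in disjoint discs.

\subsection{Realizing formal solutions}

In the next statement we disregard changes in the second homotopy of a genuine solution that are supported in small discs of the smooth locus. They will have no effect in Sect.~\ref{s res}.

\begin{prop}\label{prop realize}
(1) Every formal solution is crease equivalent to a $C^0$-close genuine one. This holds relative to a closed set near which it is already genuine.

(2) Crease equivalent genuine solutions are joined by a path of genuine solutions, interrupted by finitely many crease kinks and changes of ridge datum away from $Q$.
\end{prop}

\begin{proof}
In (2), insert the small creases by kinks. We then have a path of formal solutions with genuine ends. In (1), take the constant path. In both cases we regard the existing ridges as part of $\Lambda$.

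\medskip
\emph{(Step 1)} We make the path genuine near the singular strata, in order of dimension. Such a stratum has positive codimension in its root, where we extend half-spaces slightly. By Thm.~\ref{thm AG}(1) we can make the root transverse to $F$ near the relevant compact part of the stratum, in the prescribed formal class. Contact Hamiltonians vanishing to second order along the root act transitively on the planes transverse to it, and can be cut off to be $C^0$-small. By Prop.~\ref{prop cone}(2), we can use them to make $F$ positive along the stratum, and hence near it.

What remains is a compact smooth manifold with boundary. Triangulate it finely and treat the $(d-1)$-skeleton in the same way. We are left with small discs on which the solutions are genuine near the boundary.

\medskip
\emph{(Step 2)} Consider a path of formal solutions on a disc that is genuine near the boundary and at the initial time. We claim it can be replaced by a path of genuine solutions with crease kinks, each crease equivalent to the given one. If the final solution is genuine, its Legendrian is kept. We allow the foliation to vary with time. By Step 1 we can pass to smaller discs, on which the foliations are pulled back from a fixed one.

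Apply Thm.~\ref{thm AG}(2) in a thin neighborhood of the disc. Along a cusp edge the front is the product of the edge with a cusp. Replace that cusp by its tree. Up to isotopy this inserts an arch over each annulus, with lower arches over inner annuli. The result is a path of good Legendrians, except that at births and deaths a thin crease appears or disappears along a whole sphere $S$.

To make these events local, we let each double fold carry a companion: a thin crease of the same type, parallel to its outer edge. A birth now creates creases along the boundary of $S\times[0,1]$. This domain consists of a $0$-handle and a $(d-1)$-handle. So the birth is achieved by two crease kinks and isotopies of the hypersurface, through good Legendrians. Deaths are treated in the same way. (When $d=1$, each interval gets a companion, and the two together count as an annulus.)

It remains to check that a birth preserves the crease equivalence class. An innermost arch can be shrunk, so any formal solution containing it is homotopic to the insertion of a small crease. Remove in this way, one at a time, the arches in the disc bounded by $S$, both before and after the birth. The new creases are then innermost and can be removed as well. The results agree.

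\medskip
\emph{(Step 3)} Every formal solution on a disc $D$, genuine near $\partial D$, is the end of a path as in Step 2. Indeed, the unitary frames of the contact distribution over a fiber of $S^*\R^n$ form the space $O_n\times_{O_d}U_d$. This fibers over the Lagrangian Grassmannian with fiber $O_n$, and the fiber corresponds to conormal lifts of immersions. So the formal solution deforms the differential of $D$ into $O_n$, relative to $\partial D$.

By the Smale--Hirsch theorem, the result is represented by an immersion $D\to\R^n$ extending the given front near $\partial D$. By the $h$-principle for Legendrian immersions, its conormal lift is regularly homotopic to $D$, relative to $\partial D$ and in the given formal class. (See~\cite{EM} for both.) Thicken the regular homotopy to contact immersions of a neighborhood of $D$ in $J^1D$, and pull back the vertical foliation. This is the required path.

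\medskip
Steps 2 and 3 prove (1). For (2), each disc is near $Q$ during finitely many time intervals. If such an interval contains an end of the path, apply Step 2 from that end. Otherwise use Step 3 to begin. Just outside these intervals the disc is away from $Q$, and there we undo the isotopy and remove the new ridges.
\end{proof}

\subsection{Obstruction theory}

Since $U/U_d$ is $2d$-connected, $\Phi$ is $(d-1)$-connected and
$$
\pi_d\Phi=\pi_{d+1}(U/O,U_d/O_d)\simeq\pi_d(O/O_d).
$$
This group is $\Z$ for even $d$ and $\Z/2$ for odd $d$. The group $\pi_{d+1}\Phi$ is finitely generated. A ridge datum supported in a small half-ball alters the section $\sigma$ by an element of $\pi_d\Phi$, which we call its class.

\begin{lemma}\label{lem generator}
The class of a hemisphere generates $\pi_d\Phi$. There are simple ridge data $\kappa_+,\kappa_-$ whose classes are a generator and its negative.
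\end{lemma}

\begin{proof}
The planes containing $ie$ form a submanifold of codimension $d+1$ in $U_{d+1}/O_{d+1}$. Symplectic reduction retracts its complement onto $U_d/O_d$. So a relative disc meeting it once transversely generates $\pi_d\Phi$ as a $\pi_1$-module, and hence as a group.

For a hemisphere, $u$ runs once over $S^{d-1}$. The canonical homotopy therefore factors, with degree $\pm1$ on the boundary, through the disc
$$
(f,u)\longmapsto\exp(i\pi f\,u\otimes u)\,\R^{d+1},\qquad f\in[0,1],\quad u\in S^d,\ u\cdot e\geq0,
$$
in which the faces $f=0$ and $f=1$ are collapsed. This disc meets the submanifold only at $(\frac12,e)$, and does so transversely.

Let $\kappa_+$ be a hemisphere with value $1$. For odd $d$ put $\kappa_-=\kappa_+$. For even $d$, note that a smaller hemisphere with value $0$ inside $\kappa_+$ cancels its class, since together they induce on $\Lambda$ the ridges of a crease. Let $\kappa_-$ be $\kappa_+$ with two disjoint such hemispheres inside.
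\end{proof}

Fix the following finite list of local changes.
\begin{enumerate}
\item[(a)] On each of the three models, change the null-homotopy on the central $(d-1)$-cell by either generator of $\pi_d\Phi$. Insert a copy of $\kappa_\pm$ on each adjacent sheet so that it extends.
\item[(b)] Insert $\kappa_+$ together with $\kappa_-$; or a hemisphere of either sign together with the $\kappa_\pm$ that cancels it; or a small crease of either type.
\item[(c)] Change the null-homotopy on a smooth disc by a member of a finite symmetric generating set of $\pi_{d+1}\Phi$.
\end{enumerate}

\begin{prop}\label{prop formal}
(1) Every position carries a formal solution after copies of $\kappa_\pm$ are inserted. This holds relative to a given solution near a closed set.

(2) Let $\Lambda_s\subset O$ be an isotopy. Suppose $\Lambda_0$ and $\Lambda_1$ have been given formal solutions by inserting copies of $\kappa_\pm$. Then these solutions are related by homotopies, changes of ridge datum away from $Q$, and the changes (a)--(c) or their inverses.
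\end{prop}

\begin{proof}
Triangulate compatibly with the strata. The only obstruction in (1) is an element of $\pi_d\Phi$ on each top simplex, and copies of $\kappa_\pm$ cancel it.

For (2), take the triangulation and a subdivision $s_0<s_1<\cdots$ of the parameter interval to be fine. At each interior $s_i$, choose a solution by (1) on the simplices that come near $Q$ during an adjacent interval. On the other simplices we may add and remove ridges freely. Transport the solution at $s_i$ to $s_{i+1}$, and compare it with the one chosen there.

The two are homotopic on the $(d-2)$-skeleton. On each $(d-1)$-simplex they differ by an element of $\pi_d\Phi$, which (a) removes. On each top simplex their ridges then have the same total class. So by (b) we can give them the same numbers of $\kappa_+$ and $\kappa_-$, and an isotopy matches these up. They now differ by an element of $\pi_{d+1}\Phi$, which (c) removes.
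\end{proof}

By Prop.~\ref{prop realize}(1), each local change in the list is crease equivalent to a genuine one, relative to the complement of a compact set. Choose one such kink for each. Together with the crease kinks, these are the \emph{listed kinks}.

\begin{corollary}\label{cor class}
A formal solution determines a genuine solution up to paths, listed kinks, and changes of ridge datum away from $Q$. This class is preserved by all the operations in Prop.~\ref{prop formal}(2).
\end{corollary}

\begin{proof}
The first statement and homotopy invariance are Prop.~\ref{prop realize}. Solutions that agree near $Q$ can be realized in the same way. For a local change, realize the given solution and then apply the corresponding kink.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Resolution algorithm}\label{s res}

Let $\cC=(K,\iota,V_j)$ be a configuration on a presented domain whose top handle has index $k$. We will extend $K$ through this handle.

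\subsection{Setup}

Choose a radial cutoff $\beta(x)$ that equals $1$ on $\{|x'|,|x''|\leq2\}$, is supported in $\{|x|<R\}$, and satisfies $|x|\,|d\beta|\leq1/10$. Let $\chi_1$ equal $1$ near $[0,1]$ and be supported in $[0,2)$. Rescale the chart so that it contains
$$
\Pi=\{|x'|,|x''|\leq R,\ |p|\leq2\}
$$
as a small neighborhood of the zero. Let $Z^\flat$ be the Liouville field defined by
$$
G^\flat=(1-\beta(x)\chi_1(|p|))\,G_0 .
$$
It equals $p\partial_p$ where $|x'|,|x''|\leq2$ and $|p|\leq1$. Its forward flow embeds the unit cosphere bundle $U=S^*\{|x'|,|x''|<2\}$ in $\partial V_j$. Set $Q=S^*\{|x'|\leq\frac32,\ |x''|\leq1\}$.

A \emph{grading} is a homotopy over the chart between the polarization of $V_j$ and the vertical one. Gradings form a torsor over $\pi_1(U/O)=\Z$.

\subsection{Thin positions}

Suppose $k>0$. Call a Legendrian in $\partial V_j$ \emph{thin} if its backward orbits under the original field meet $\Pi$ only where $|x''|<\eta$. This says that it lies in a certain open set $O$.

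A backward $Z^\flat$-orbit spends a bounded time in $\{1\leq|p|\leq2\}$, where $|\dot x''|\leq C(|x''|+\delta R)$. After that $|x''|$ does not increase. We fix $\delta$ and $\eta$ so small that
\begin{equation}\label{eq thin}
\text{backward $Z^\flat$-orbits of a thin Legendrian have $|x''|<\tfrac12$ in $\Pi\cap\{|p|\leq1\}$.}
\end{equation}

If $k=0$, the handle is a separate ball. Let $O$ consist of $S^*\{|x|<\frac12\}$ and the other boundary components. Let $O_0\subset O$ be the Darboux chart $\{p_1>0\}$ over a small cube centered at $0$. Call a Legendrian thin if it lies in $O$ and its part on this ball is isotopic within $O$ into $O_0$. Again~\eqref{eq thin} holds.

\begin{lemma}\label{lem thin}
Every compact arboreal Legendrian becomes thin after an isotopy and a rescaling of the chart. Every isotopy between thin Legendrians can be deformed, relative to its ends, to a thin one, if the chart may be rescaled along the way.
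\end{lemma}

\begin{proof}
Let $k>0$. The plane $\{x'=p=0\}$ flows out to a sphere of dimension $n-k-1$ in $\partial V_j$. A generic path of Legendrians misses this sphere, because $n+(n-k-1)<2n-1$. As $a\to0$, the set $\{|x'|\leq aR,\ a\eta\leq|x''|\leq aR,\ p=0\}$ flows out into smaller and smaller neighborhoods of the sphere. So the path becomes thin if we first shrink the $x$-scale and then shrink the $p$-scale enough. Shrinking the $p$-scale preserves thinness. This lets us join the new scales to the given ones at both ends.

Let $k=0$. We may assume that the ends lie in $O_0$. A generic path misses a point of $S^{2n-1}$, whose complement is the standard $\R^{2n-1}$. A contracting contact flow, cut off on a ball in $O_0$ that contains both ends, compresses the path into $O_0$.
\end{proof}

\subsection{Descent through a handle}

Choose a grading and a thin genuine solution with generic front $H$. These exist by Lemma~\ref{lem thin} and Props.~\ref{prop formal}(1) and~\ref{prop realize}(1). We continue to write $K$ and $\Lambda$ after the ridges have been inserted. Choose $c\in(1,\frac32)$ so that the \emph{wall} $\{|x'|=c\}$ is transverse to $H$, and set
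$$
M=\{|x'|\leq c,\ |x''|\leq1\}.
$$
Using Prop.~\ref{prop thick}(1), choose a field $v$ on $\R^n$ with the following properties.
\begin{enumerate}
\item Near $M$ it is gradient-like, tangent to $H$ and to $\{|x''|=1\}$, and has admissible zeros.
\item On $\{\beta>0\}$ we have $x'\cdot v<0$ where $|x'|\geq c$, and $x''\cdot v>0$ where $|x''|>1$.
\item Outside $\{|x'|,|x''|<2\}$ it equals $\beta v_0$.
\end{enumerate}
For small $\eps>0$, replace $G_0$ by
\begin{equation}\label{eq G}
G=G^\flat+\eps\chi(|p|)\,p\cdot v .
\end{equation}
Let $K_1$ be the union of $K$ with the backward orbits of $\Lambda\cup M$, followed down to $\partial V_{j-1}$.

\begin{prop}\label{prop descent}
The space $K_1$ is arboreal. It is part of a configuration $\cC_1$ on $V_{j-1}$ with $W(\cC_1)=W(\cC)$.
\end{prop}

\begin{proof}
Interpolate linearly from $G_0$ to~\eqref{eq G} with $\beta v_0$ in place of $v$, and then follow a gradient-like path from $\beta v_0$ to $v$. By~\eqref{eq growth} this is a Weinstein homotopy, since orbits leaving $\Pi$ do not return. At the end, $K_1$ contains the stable manifolds of all the new zeros.

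We claim that near $M$ the set $K_1$ equals $\{|x''|\leq1,\ p=0\}\cup\Cone(\Lambda)$. On the zero section this follows from the choice of $v$ and thinness. Now take a point of $K_1$ near $M$ with $p\neq0$. By~\eqref{eq thin}, its forward orbit reaches $\{|p|=1\}$ at a point of $\Lambda$ with $|x''|<\frac12$. While $\chi=1$ its base point follows $\eps v$ near $M$, and $|x'|$ cannot increase beyond the wall. The remaining time is bounded, and during it $|x'|$ grows by at most $O(\eps)$. So this point of $\Lambda$ lies over the region where $v$ is tangent to $H$. There the cone is invariant, because $\chi\,p\cdot v\in\fJ$. This proves the claim, the reverse inclusion being clear from the same invariance.

By Prop.~\ref{prop cone}, $K_1$ is arboreal near $M$. Every other new point flows forward to a neighborhood of $M$ or of $\Lambda$, so $K_1$ is arboreal everywhere. Its end is arboreal by Lemma~\ref{lem patch}(3), and the Liouville field on it is admissible.

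Near $M$, the grading and Prop.~\ref{prop cone}(3) identify $P$ with the given polarization. The genuine solution matches this identification with $\sigma$ along the cone, and the flow carries it to the new end. This defines $\cC_1$. Together with Lemma~\ref{lem ridge}, the homotopy above gives $W(\cC_1)=W(\cC)$.
\end{proof}

We call $\cC_1$ a \emph{descent} of $\cC$. For a fixed solution and wall, the other choices change it by a deformation. Changing the second homotopy of the solution on a small disc has no effect, since the disc can be shrunk away from the wall. A descent alters $K$ only in a collar of its end. For $k>0$ it can be performed within any neighborhood of the stable and unstable manifolds of the zero.

\begin{defn}
A \emph{resolution} of $\cC$ is the compact arboreal space obtained by descending through all the handles in turn.
\end{defn}

The thickening of any resolution of $\cC$ is $W(\cC)$.

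%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Invariance of resolutions}\label{s inv}

\subsection{Choices in one handle}

\begin{prop}\label{prop handle}
There is a finite list of sound moves and sound boundary moves with the following property. If two configurations are joined by a deformation along a path of presentations, then any descents of them are related by such deformations and members of the list.
\end{prop}

\begin{proof}
\emph{(Step 1) Moving the wall.} Fix a solution with generic front $H$ and two walls. Between them, perturb $|x'|$ to a stratified Morse function $g$ with distinct critical values, and use its level sets as walls. Away from the critical values the descent changes by a deformation.

At a critical point, take the box $B$ of Lemma~\ref{lem Morse}, and let $B_0$ be its face on the outer wall. For the inner wall choose a field $v_-$ that satisfies $dg(v_-)=-1$ between the two walls. Arrange that it is tangent there to the side of $B$, and to $H$ outside a compact subset of $\interior B$. A field $v_+$ for the outer wall is obtained by changing $v_-$ inside $B$ only.

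The two descents agree except over $B$ and along the backward orbits from there. These orbits cross $\{x\in B_0,\ |p|<\frac12\}$, which is an open subset of $J^1B_0$ with coordinate $z=\eps\,p\cdot v$. Outside a compact set, both Legendrians there equal the zero section together with the conormal cone of $H\cap B_0$. The dilation $(p,z)\mapsto(tp,tz)$ preserves this set. It therefore lets us embed an arbitrarily large ball of $J^1(\interior B_0)\simeq\R^{2d+1}$, after an isotopy.

So the descents differ by a boundary move, which we call a \emph{wall move}. Varying the box, the metric or $\eps$ changes it only by a deformation. By Lemma~\ref{lem Morse}, finitely many wall moves suffice. They are sound: apply~\eqref{eq lift} to a path from $v_-$ to $v_+$, and take as invariant set the zero section together with the backward orbits of the unchanged part. On both sides the polarization is the vertical one.

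\medskip
\emph{(Step 2) Paths of genuine solutions.} The trace of the fronts in $\R^n\times[0,1]$ is the front of a good Legendrian. We can make it generic, since distinct sheets over a point move independently and a single good germ is generic by Prop.~\ref{prop cone}. We can also make the parameter a stratified Morse function, since a perturbation of the parameter is absorbed by a diffeomorphism of $\R^n\times[0,1]$.

Away from the critical points the fronts are locally trivial. At a critical point they change inside a ball, in one of finitely many ways by Lemma~\ref{lem Morse}. By Step 1, we may take the wall to avoid this ball and to be transverse to the front. If the ball is outside $M$, the descent changes by a deformation. If it is inside, the descent changes by a \emph{front move}, which is sound by Lemma~\ref{lem ball}.

\medskip
\emph{(Step 3) Kinks.} By general position, a kink takes place over a small ball that meets neither the wall nor any other sheet of the front. If the ball is inside $M$, the descent changes by a \emph{kink move}, determined by the kink. It is sound by Lemmas~\ref{lem ridge} and~\ref{lem ball}. If the ball is outside $M$, the descent changes by an isotopy and ridge moves. The same holds for a change of ridge datum away from $Q$.

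By Cor.~\ref{cor class}, every thin formal solution now determines a descent up to deformations and the moves found so far. This class is preserved by the operations of Prop.~\ref{prop formal}(2).

\medskip
\emph{(Step 4) Comparing two solutions.} Suppose the gradings agree along the given path of presentations. Let $\mu_0,\mu_1$ be the two ridge data. They are simple, so we may take their supports to lie in disjoint half-balls. Using the local changes (b), insert a small copy of $\mu_1$ in the first solution and a small copy of $\mu_0$ in the second. Both are now formal solutions on $\Lambda^{\mu_0+\mu_1}$ with copies of $\kappa_\pm$ inserted.

The two positions and the given deformation provide an isotopy between the two embeddings of $\Lambda^{\mu_0+\mu_1}$. Make it thin by Lemma~\ref{lem thin}. By Gray stability and isotopy extension we may regard the sets $U$, $Q$ and $O$ as fixed. Now Prop.~\ref{prop formal}(2) and Step 3 relate the descents.

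\medskip
\emph{(Step 5) Gradings.} If $k<n$, rotate the chart through the angle $\pi$ in the last complex coordinate. This is a path of presentations. It ends at the reflection of the chart in $x_n$, which has the same descents as the original chart. The vertical plane has made a half turn, so the grading has changed by one.

If $k=n$, we may assume that $\Lambda$ misses the belt sphere. Then a descent just adds a disjoint disc to $K$. Changing the grading by one amounts to giving this disc the ridge datum $\mu\equiv\pm1$, and Lemma~\ref{lem ridge} applies.
\end{proof}

\subsection{Transfer of boundary moves}

\begin{prop}\label{prop transfer}
To each sound boundary move one can associate a sound move, its \emph{transfer}, with the following property. If two configurations differ by the boundary move, then they have descents that differ either by the same boundary move or by its transfer.
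\end{prop}

\begin{proof}
Suppose the top handle has positive index. Shrink the ball $\fD$ towards a point off the belt sphere, and perform the same descent for both configurations away from it. The same works for a $0$-handle whose boundary does not contain $\fD$. So we may assume that $\fD$ lies in the boundary of the top handle, of index $0$.

\medskip
\emph{(Step 1) The model.} Embed $\fD$ in $O_0$, and choose a ball $\fD_1$ with $\fD_0\Subset\fD_1\Subset\fD$. Let $\Lambda_A$ be the end of $A$. Choose a cosphere fiber $\ell$ that meets $\interior\fD_0$ and misses $\Lambda_A$. Let $\cN\subset J^1\ell$ be a thin neighborhood of $\ell$, disjoint from $\Lambda_A$.

Let $\psi:\ell\to[0,1]$ vanish near $\fD_1$ and equal $1$ near $\ell\setminus\interior\fD$. Consider the contact maps of $J^1\ell$ induced by
\begin{equation}\label{eq squeeze}
(q,w)\longmapsto\big(q,(1-t\psi(q))\,w\big),\qquad0\leq t<1 .
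\end{equation}
Their derivatives are uniformly bounded, so they keep some smaller tube $\cN'$ inside $\cN$. Choose balls $B'\Subset B$ around the base point of $\ell$ with $S^*B\subset\interior\cN'$.

By an isotopy supported in $\fD_1$, contract a neighborhood of $\fD_0$ into $S^*B'$. Make the end of $A$ genuine and generic over $B$. This uses a $C^0$-small isotopy and ridges in small discs. Use the same isotopy for the end of $A'$, and the same ridges away from the contracted ball. Then make this end genuine and generic as well, relative to the part where the two agree. Adjust $B'$ and $B$ so that the spheres between them are transverse to the front.

Attaching $A$ and $A'$ to $B$ along the cones over these ends gives a move. It is sound by Lemmas~\ref{lem ball} and~\ref{lem ridge}. This is the transfer, and it has been chosen without reference to any configuration.

\medskip
\emph{(Step 2) An application.} Contact embeddings of a ball are isotopic, so we can move the given ball to the model position. As in Lemma~\ref{lem thin}, compress the rest of $\Lambda$ into $O_0$ while fixing $\fD$. Choose the grading to match the model.

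By general position, $\Lambda\setminus\fD$ misses $\ell$. For $t$ close to $1$, the map~\eqref{eq squeeze} therefore takes $\cN'$ off $\Lambda\setminus\fD$. Extend these maps from $\cN'$ to an ambient isotopy supported in $\cN\setminus\fD_1$. Its inverse moves $\Lambda\setminus\fD$ off $\cN'$ and fixes $\Lambda\cap\fD$.

Now apply the modifications of Step 1. Over $B$ the two Legendrians are exactly those of the model, and elsewhere they agree. Extend the genuine solutions in the same way for both, by a $C^0$-small change relative to $S^*B$. The two descents differ by the transfer.
\end{proof}

\subsection{Weinstein homotopies}

For each cancelling pair in Sect.~\ref{ss handles}, fix descents of the empty space through its two handles. The result is a compact arboreal space whose end lies in the Darboux ball of the birth. Adding it as a new component is a boundary move, which we call a \emph{bud}. It is sound by Prop.~\ref{prop descent}.

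Let $\cM_n'$ consist of the moves of Prop.~\ref{prop handle}, the transfers of its boundary moves, and the transfers of the buds.

\begin{thm}\label{thm res}
Modulo $\cM_n'$, a resolution of $\cC$ is independent of all choices. Its class $\Res(\cC)$ is invariant under all deformations of $\cC$, including arbitrary Weinstein homotopies of $V$.
\end{thm}

\begin{proof}
We first show, by induction on the number of handles, that the class is well defined for presented $V$, and is unchanged by paths of presentations, listed moves, listed boundary moves and buds. With no handles this is Lemma~\ref{lem patch}(2). In the inductive step, independence of the first descent and invariance along paths follow from Prop.~\ref{prop handle}. A move in the interior commutes with descent. Boundary moves and buds are handled by Prop.~\ref{prop transfer}.

It remains to consider the other operations of Sect.~\ref{ss handles}. A reflection of a chart does not change the set of descents. If two consecutive zeros are not joined by an orbit, their descents can be made in disjoint regions, so they commute. At a birth, first descend through the higher handles, and then isotope $\Lambda$ off the Darboux ball of the birth. The fixed descents through the new pair now add a bud.
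\end{proof}

\subsection{Recovering a skeleton}

\begin{prop}\label{prop recover}
There is a finite list $\cM_n\supset\cM_n'$ of sound moves such that every compact arboreal space $K$ without negative end represents $\Res(\emptyset,\emptyset,W(K))$ modulo $\cM_n$.
\end{prop}

\begin{proof}
By the proof of Prop.~\ref{prop thick}(1), there is an admissible field of the following form near each zero. We have
$$
K=\R^k\times K'\subset T^*\R^k\times\R^{2(n-k)},
$$
and the field is the lift of $-\delta x'$ plus a fixed linear expanding field preserving $K'$. There are finitely many such models. By rescaling, any compact part of a model embeds near a zero of that type.

Let $V_j$ be the sublevel sets, and let $\cC_j$ be the configuration formed by $K\setminus\interior V_j$ and $V_j$. The first of these is $(K,\emptyset,\emptyset)$ and the last is $(\emptyset,\emptyset,W(K))$. So it suffices to relate $\Res(\cC_j)$ and $\Res(\cC_{j-1})$ by one sound move that depends only on the model of the $j$th zero.

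If $k=0$, the move replaces the cone $K'$ by a fixed descent of its link through the ball.

Let $k>0$. Deform $-\delta x'$ through slow gradient-like fields, fixed near $0$ and outside a compact set, until it has two concentric invariant spheres. The inner sphere is normally repelling, the outer one is normally attracting, and each carries two zeros. Lift this deformation using a cutoff in $|p'|^2+|z|^2$, where $z\in\R^{2(n-k)}$. This function increases along the flow as in~\eqref{eq growth}, so we get a Weinstein homotopy. The Hamiltonians lie in $\fJ$, so $K$ remains invariant. The origin is a sink in $\R^k$, so it can be kept above the new zeros.

Let $Y^-$ be a Weinstein neighborhood of the inner sphere, and let $Y^+\supset Y^-$ be one of the disc it bounds. Our homotopy deforms $\cC_j$ and $\cC_{j-1}$ to the configurations that $K$ defines on
$$
(V_{j-1}\sqcup Y^+)\cup h\cup h'\qquad\text{and}\qquad(V_{j-1}\sqcup Y^-)\cup h\cup h'
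$$
respectively. Here $h,h'$ are the handles of the outer sphere. No orbit joins their zeros to the origin.

By Thm.~\ref{thm res}, we may compute $\Res$ with any presentations and descents. Choose them for $h$, $h'$ and $Y^\pm$ once and for all in the model, using the same descents through $h$ and $h'$ in both cases. We reach two configurations on $V_{j-1}$ that agree outside a neighborhood of $Y^+$. There, one of them is a fixed resolution inside $Y^+$. The other is $K\cap(Y^+\setminus Y^-)$ together with a fixed resolution inside $Y^-$. This is the required move, which we call a \emph{cell move}.

In any ambient space, both sides of a cell move arise from one configuration having $Y^+$ (or the ball, if $k=0$) as a component of its domain. By Prop.~\ref{prop descent}, both have the thickening of that configuration. So cell moves are sound.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm main} and Cor.~\ref{cor main}]
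The moves in $\cM_n$ are sound, so the map in the theorem is well defined. By Thm.~\ref{thm res}, the assignment $W\mapsto\Res(\emptyset,\emptyset,W)$ is a well-defined map in the other direction. It is a right inverse by Prop.~\ref{prop descent} and a left inverse by Prop.~\ref{prop recover}. The corollary follows from the theorem and Prop.~\ref{prop thick}(2).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Appendix: moves and constants}

The list $\cM_n$ has five parts.
\begin{enumerate}
\item \emph{Ridge moves}: Morse surgeries on a ridge in the interior of a smooth sheet (Lemma~\ref{lem ridge}).
\item \emph{Front moves}: Morse accidents in a path of good fronts (Prop.~\ref{prop handle}, Step 2).
\item \emph{Kink moves}: one for each crease kink and each local change (a)--(c) (Prop.~\ref{prop handle}, Step 3).
\item \emph{Transfers} of the ridge moves at the end, the wall moves and the buds (Prop.~\ref{prop transfer}).
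\item \emph{Cell moves}: one for each tree with marked leaves and each possible index (Prop.~\ref{prop recover}).
\end{enumerate}

The constants $R$, and then $\delta$ and $\eta$, depend only on $n$. In each descent the remaining choices are made in this order: the $x$-scale of the chart, its $p$-scale, the grading, the genuine solution, the wall, the field $v$, and finally $\eps$.

\end{document}
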